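\documentclass[a4paper,12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\setenumerate[1]{label={(\arabic*)}}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\N}{\mathbb{N}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\T}{\mathbb{T}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\cB}{\mathcal{B}}
\newcommand*{\cH}{\mathcal{H}}
\newcommand*{\cK}{\mathcal{K}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Rigidity of $C^*$-algebras of Bernoulli extensions of dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

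\begin{document}
\maketitle

\begin{abstract}
We show that the reduced $C^*$-algebra of the Bernoulli extension of a minimal zero-dimensional dynamical system, with a torus as the alphabet, determines the groupoid of the system up to Kakutani equivalence.
No subalgebra, grading or trace is part of the data, and the acting group need not be amenable or exact.
In particular, for all countably infinite groups $G$ and $H$, the algebras $C^*_r(\Z\wr G)$ and $C^*_r(\Z\wr H)$ are isomorphic if and only if $G\cong H$.
For multivariable dynamical systems, we obtain a class of tensor algebras whose $C^*$-envelopes have a complete dynamical invariant up to stable isomorphism.
\end{abstract}

\section{Introduction}

How much of a dynamical system can be read off from its operator algebra?
For $C^*$-algebras the usual answer is: rather little.
The crossed product of a minimal homeomorphism of the Cantor set, for example, retains only its strong orbit equivalence class~\cite{GPS95}.

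There are two established remedies, and both keep track of a subalgebra.
The first keeps the functions on the phase space, which leads to the reconstruction of groupoids by Renault~\cite{Ren08} and by Carlsen, Ruiz, Sims and Tomforde~\cite{CRST21}.
The second goes back to Arveson~\cite{Arv67} and keeps a non-selfadjoint subalgebra.
For a tuple of continuous maps, this is the tensor algebra of Davidson and Katsoulis~\cite{DK11}, which determines the tuple up to piecewise conjugacy.
Bilich~\cite{Bil25} proved that piecewise conjugacy is not a complete invariant.
His proof combines a homotopy obstruction with a \emph{rigidification}, an enlargement of the system that restricts the possible isomorphisms.

In this paper, we show that one canonical enlargement makes the subalgebra unnecessary.
Let $G$ be a countably infinite group acting minimally on a compact zero-dimensional metrizable space $Z$, and let $1\leq d\leq\infty$.
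The \emph{Bernoulli extension} of this system is the diagonal action on $Z\times(\T^d)^G$.
Its reduced crossed product is
\[
\cB_d(Z,G)=C\bigl(Z\times(\T^d)^G\bigr)\rtimes_r G\cong C(Z)\rtimes_r(\Z^d\wr G),
\]
where $\Z^\infty$ is the free abelian group of countable rank.
To include non-invertible systems, we also allow partial actions, and we call the resulting objects \emph{base systems} (Definition~\ref{d:base}).
No freeness is assumed.

\begin{theorem*}[\ref{t:main}]
Let $(Z,G)$ and $(W,H)$ be base systems.
If $\cB_d(Z,G)$ and $\cB_{d'}(W,H)$ are stably isomorphic, then the groupoids $G\ltimes Z$ and $H\ltimes W$ are Kakutani equivalent.
For $d=d'=\infty$, the converse also holds.
\end{theorem*}

The case where $Z$ is a point gives a rigidity theorem for group $C^*$-algebras.

\begin{theorem*}[\ref{t:wreath}]
Let $G$ and $H$ be countably infinite groups and let $1\leq d,d'\leq\infty$.
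Then $C^*_r(\Z^d\wr G)$ and $C^*_r(\Z^{d'}\wr H)$ are stably isomorphic if and only if $d=d'$ and $G\cong H$.
\end{theorem*}

The analogous statement for von Neumann algebras is false, since $L(\Z\wr G)$ is the hyperfinite factor for every infinite amenable $G$.
It is also false for $C^*_r(G)$ itself, even among torsion-free groups, as Curda, Hua and Slutsky recently showed~\cite{CHS26}.

Our approach is topological.
Call a point of the Bernoulli extension \emph{transient} if it has trivial stabilizer and is isolated in its orbit.
The orbit of such a point gives an irreducible representation whose image contains the compact operators.
As the alphabet is connected, a transient point $x$ can be moved to $gx$ through transient points.
This produces a loop of representations, and $g$ is recovered as its monodromy.

The main difficulty is to prove that an abstract isomorphism preserves these representations.
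Every subgroup of $G$ occurs as a stabilizer in $\T^G$, and $G$ may be non-exact, so we cannot rely on a description of the primitive ideals.
We use the automorphism group instead.
Automorphisms connected to the identity preserve the ideals induced from closed invariant sets.
Hence every equivariant flow of the first extension preserves the induced ideals of the second, and there are enough flows to force the two families of ideals to coincide.

The paper is organized as follows.
Section~\ref{s:prelim} fixes the notation.
Sections~\ref{s:deform} and~\ref{s:iso} form the operator-algebraic part: we show that induced ideals are preserved first by deformations and then by all isomorphisms.
Section~\ref{s:homotopy} studies loops of transient points.
In Section~\ref{s:reconstruct}, we reconstruct the base system.
Section~\ref{s:applications} treats wreath products and multivariable dynamical systems.

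We close with related results.
The closest one is Popa's strong rigidity theorem~\cite{Pop06}, by which $L(\Z\wr G)$ determines $G$ within the class of w-rigid ICC groups.
Its deformation/rigidity proof uses relative property~(T), which plays no role here.
Groups that are determined among \emph{all} groups by their reduced $C^*$-algebras are called $C^*$-superrigid.
Examples include finitely generated torsion-free two-step nilpotent groups~\cite{ER18} and certain non-amenable groups~\cite{CI18,ACF26}.
We do not prove superrigidity, because both algebras in our theorems come from Bernoulli extensions.
On the other hand, the acting groups are unrestricted.

The $K$-theory of wreath products was computed, under the Baum--Connes conjecture, in~\cite{Li19,CEKN22}.
Bell~\cite{Bel26} used configurations with a single non-zero letter to show that certain wreath product $C^*$-algebras are not pure.
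Our flows are continuous versions of the marker automorphisms of symbolic dynamics~\cite{Hed69}.
The relation between selfadjoint and non-selfadjoint classification, in the presence of gauge actions and coefficient algebras, was studied by Dor-On, Eilers and Geffen~\cite{DEG20}.

\section{Preliminaries and notation}\label{s:prelim}

Groups are countable, and ideals are closed and two-sided.
We write $\cK$ for the compact operators on $\ell^2(\N)$, $e_{11}\in\cK$ for a rank-one projection, and $\N^*$ for the one-point compactification of $\N$.

\subsection{Bernoulli extensions}

A partial action of $G$ on $Z$ assigns to each $g\in G$ a homeomorphism $z\mapsto gz$ between open subsets of $Z$.
It is required that $e$ acts as $\id_Z$, that $g^{-1}$ acts as the inverse of $g$, and that $gh$ extends the composition of $g$ and $h$.
The groupoid $G\ltimes Z$ consists of the pairs $(g,z)$ for which $gz$ is defined.
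The set of \emph{sites} over $z$ is
\[
G^z=\{g\in G\colon g^{-1}z\text{ is defined}\}.
\]
It satisfies $G^{gz}=gG^z$.
For an ordinary action, $G^z=G$.

\begin{definition}\label{d:base}
A \emph{base system} $(Z,G)$ is a minimal partial action with clopen domains on a non-empty compact zero-dimensional metrizable space, such that every $G^z$ is infinite.
The groupoids of two base systems are \emph{Kakutani equivalent} if their restrictions to some non-empty clopen sets are isomorphic topological groupoids (cf.~\cite{Mat12}).
\end{definition}

Let $\T=\R/\Z$ and $K=\T^d$, with the invariant metric $|k|=\sum_i2^{-i}|k^{(i)}|$, where $k^{(i)}$ is the $i$th coordinate.
The \emph{Bernoulli extension} of $(Z,G)$ is the compact space
\[
X=\{(z,(x_g)_{g\in G})\in Z\times K^G\colon x_g=0\text{ for }g\notin G^z\}.
\]
We denote the projection to $Z$ by $p$ and call $x_g$ the \emph{letter} of $x$ at $g$.
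The point $gx$ is defined whenever $gp(x)$ is, by $p(gx)=gp(x)$ and $(gx)_h=x_{g^{-1}h}$.
A \emph{subshift} is a closed invariant subset of $X$.
Every path in $X$ stays in one fiber of $p$.

On each fiber, we have the invariant \emph{uniform metric} $\rho(x,x')=\sup_g|x_g-x'_g|$.
We fix a compatible metric $\dist$ on $X$ that is dominated by $\rho$ on the fibers.

A \emph{cylinder} with \emph{window} $E$ is a set
\[
U=\{x\colon p(x)\in V,\ x_h\in O_h\text{ for }h\in E\}.
\]
Here $V$ is clopen, the $O_h$ are open, $E$ is finite, all of them are non-empty, and $E\subset G^z$ for $z\in V$.
We say that $U$ \emph{occurs} in $x$ at a site $g$ if $g^{-1}x\in U$.
A \emph{place} for $U$ over $z$ is a set $gE$ with $g^{-1}z\in V$.
We can make $U$ occur at $g$ by choosing the letters on $gE$.

\begin{lemma}\label{l:places}
Every cylinder has infinitely many pairwise disjoint places over every $z\in Z$.
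\end{lemma}
\begin{proof}
By minimality and compactness, there is a finite $S\subset G$ such that every point of $Z$ is sent into $V$ by an element of $S$.
Thus every $h\in G^z$ has the form $gs$ with $s\in S$ and $g^{-1}z\in V$.
Since $G^z$ is infinite, there are infinitely many such $g$.
\end{proof}

\subsection{Transient maps}

\begin{definition}\label{d:transient}
A continuous map $x\colon C\to X$ is \emph{almost transient} if, for each $s_0\in C$, there are neighborhoods $N$ of $s_0$ and $U$ of $x(s_0)$, and a finite set $S\subset G$, such that
\[
g^{-1}x(s)\notin U\quad\text{for all }s\in N\text{ and all sites }g\notin S.
\]
It is \emph{transient} if we can always take $S=\{e\}$.
A point is transient if the corresponding constant map is.
\end{definition}

An almost transient map is transient exactly when all its values have trivial stabilizer.
Put $m=(\frac12,0,0,\ldots)\in K$.
Let $\xi(z)$ be the point over $z$ with the letter $m$ at $e$ and zeros elsewhere.
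The map $\xi\colon Z\to X$ is transient.

An \emph{$\varepsilon$-perturbation} of a continuous map $x\colon C\to X$ is a map $C\to X$ obtained by adding, for each $g$, a continuous function $C\to[-\varepsilon,\varepsilon]$ to the first coordinate $x_g^{(1)}$.
Any two $\varepsilon$-perturbations are joined by a linear homotopy.

\begin{lemma}\label{l:connect}
Let $C$ be compact, metrizable and zero-dimensional, let $x\colon C\to X$ be continuous, and let $0<\varepsilon<\frac14$.
There is a transient homotopy $(s,t)\mapsto x^t(s)$ from $\xi\circ p\circ x$ to a $2\varepsilon$-perturbation of $x$, which is $\rho$-continuous in $t$.
In particular, transient points are $\rho$-dense in every fiber.
\end{lemma}
\begin{proof}
As $C$ is zero-dimensional, $x_e-m$ has a continuous lift $b\colon C\to[-1,1]^d$.
For $g\neq e$, lift $x_g-x_e+m$ to a map $w_g$ in the same way, on the clopen set where $g$ is a site.
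Replace $w_g^{(1)}$ by a locally constant function with values in $[-\frac12+\varepsilon,\frac12-\varepsilon]$ that is within $2\varepsilon$ of it modulo $\Z$.
Set
\[
x^t_e=m+tb,\qquad x^t_g=t(b+w_g).
\]
The first coordinate of $x^t_g-x^t_e=tw_g-m$ stays at distance at least $\varepsilon$ from zero.
Hence the homotopy is transient.
\end{proof}

\subsection{Crossed products}

Put $A=\cB_d(Z,G)=C(X)\rtimes_rG$.
We refer to~\cite{Exe17} for partial crossed products.
The algebra $A$ is the closed span of the elements $fu_g$, where $f\in C(X)$ and the partial isometries $u_g$ implement the action.
Let $\E\colon A\to C(X)$ be the faithful conditional expectation.
The GNS representation $\pi_x$ of $\ev_x\circ\E$ acts on $\ell^2(G^{p(x)})$ by
\[
\pi_x(f)\delta_h=f(h^{-1}x)\delta_h,\qquad \pi_x(u_g)\delta_h=\delta_{hg^{-1}},
\]
where $\delta_k=0$ if $k$ is not a site.
For $a\in A$, the map $x\mapsto\pi_x(a)$ is norm continuous on each fiber with respect to $\rho$.

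For a subshift $F$, put
\[
I(F)=\bigcap_{x\in F}\ker\pi_x=\{a\in A\colon \E(a^*a)|_F=0\},
\]
so that $A/I(F)=C(F)\rtimes_rG$.
We call these ideals \emph{induced}.
They include each $\ker\pi_x$ and are closed under intersections.
The \emph{support} of an arbitrary ideal $I$ is the subshift defined by $I\cap C(X)=C_0(X\setminus\supp I)$.
We write $I^\natural=I(\supp I)$.

We use three standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{f:corner}
If $x$ is isolated in $F$ and has stabilizer $S$, then the corner of $C(F)\rtimes_rG$ cut down by $1_{\{x\}}$ is $C^*_r(S)$.
This algebra has a faithful tracial state, and it is a full matrix algebra only if $S$ is trivial.
\item\label{f:coaction}
There is a $*$-homomorphism $\Delta\colon A\to A\otimes_{\min}C^*_r(G)$ with $\Delta(fu_g)=fu_g\otimes\lambda_g$.
This is Fell's absorption principle~\cite[Chapter~18]{Exe17}.
\item\label{f:intersection}
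If $I\neq0$, then $\supp I\neq X$.
This holds for topologically free partial actions~\cite[Theorem~2.6]{ELQ02}, and $X$ is topologically free by Lemma~\ref{l:connect}.
\end{enumerate}

\section{Induced ideals under deformations}\label{s:deform}

We first show that the operation $I\mapsto I^\natural$ is determined by the position of the induced ideals in the ideal lattice.
For exact groups, this follows from the inclusion $I^\natural\subset I$.
The following argument avoids exactness.

\begin{lemma}\label{l:support}
For every ideal $I$ of $A$, the set $\supp I$ is the intersection of the subshifts $F$ with $I(F)\subset I$.
Thus $I^\natural$ is the smallest induced ideal containing all induced ideals that lie in $I$.
\end{lemma}
\begin{proof}
Clearly, $I(F)\subset I$ implies $\supp I\subset F$.
Let $x\notin\supp I$.
Choose a cylinder $U\ni x$ with window $E$ whose closure misses $\supp I$, so small that some $c\in K$ lies in none of the sets $O_h$.
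Let $F$ be the subshift of points in which $U$ does not occur.
Then $x\notin F$, and it suffices to prove
\begin{equation}\label{e:norm}
\|a+I\|\leq\sup_{y'\in F}\|\pi_{y'}(a)\|,\qquad a\in A.
\end{equation}

We may assume that $a$ is a finite sum $\sum f_gu_g$, where each $f_g$ depends on the base point and finitely many letters.
Then there is a finite $D\subset G$ such that $\pi_y(a)\delta_h$ depends only on $p(y)$ and the letters of $y$ on $hD$.
Since $\supp I$ is invariant, there is a continuous $f\colon X\to[0,1]$ that equals $1$ on $\supp I$ and vanishes on $gU$ for all $g\in DE^{-1}$.
As $1-f\in I$, we have $\|a+I\|\leq\sup_{y\in X}\|\pi_y(af)\|$.

Fix $y$, and let $\Sigma$ be the set of sites $h$ with $f(h^{-1}y)\neq0$.
Let $y'$ be the point in the same fiber that agrees with $y$ on $\Sigma D$ and has the letter $c$ at all other sites.
The operators $\pi_y(a)$ and $\pi_{y'}(a)$ agree on $\ell^2(\Sigma)$, so $\|\pi_y(af)\|\leq\|\pi_{y'}(a)\|$.

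Suppose that $U$ occurs in $y'$ at $k$.
By the choice of $c$, we have $kE\subset\Sigma D$, so $U$ also occurs in $y$ at $k$.
Write $k=hg$ with $h\in\Sigma$ and $g\in DE^{-1}$.
Then $h^{-1}y\in gU$, which contradicts $h\in\Sigma$.
Hence $y'\in F$, and~\eqref{e:norm} follows.
\end{proof}

In the rest of this section, representations act on separable Hilbert spaces and may be degenerate.

\begin{lemma}\label{l:limit}
A point-norm limit of representations of $A$ with induced kernels has an induced kernel.
\end{lemma}
\begin{proof}
For a representation $\pi$, put $\tilde\pi=(\pi\otimes\id)\circ\Delta$, with $\Delta$ as in~\ref{f:coaction}.
Slicing by the canonical trace of $C^*_r(G)$ is faithful and sends $\tilde\pi(a^*a)$ to $\pi(\E(a^*a))$.
Therefore, $\ker\tilde\pi=(\ker\pi)^\natural$.
It follows that $\ker\pi$ is induced if and only if $\|\pi(a)\|=\|\tilde\pi(a)\|$ for all $a$.
If $\pi_n\to\pi$ in the point-norm topology, then $\tilde\pi_n\to\tilde\pi$, as one checks on the elements $fu_g$.
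So the equality of norms passes to the limit.
\end{proof}

We call a non-zero representation $\pi$ on $\cH$ \emph{GCR} if $\pi(A)$ contains all compact operators on $\pi(1)\cH$.
If $x$ is transient, then $\pi_x(C(X))$ contains the projection onto the cyclic vector $\delta_e$, so $\pi_x$ is GCR.

\begin{lemma}\label{l:recognition}
If $\pi$ is GCR and $\ker\pi$ is induced, then the non-degenerate part of $\pi$ is equivalent to $\pi_x$ for a transient point $x$.
The orbit of $x$ is unique.
\end{lemma}
\begin{proof}
We may assume that $\pi$ is unital and identify $\pi(A)$ with $C(F)\rtimes_rG$.
Let $q\in\pi(A)$ be a rank-one projection.
The set $O=\{x\in F\colon\E(q)(x)>0\}$ is open and non-empty.

For $x\in O$, the state $\ev_x\circ\E$ does not vanish on the compact operators.
It therefore dominates a non-zero positive normal functional $\operatorname{Tr}(T\,\cdot\,)$.
Every function vanishing at $x$ annihilates the range of $T$, so $x$ is a joint eigenvalue of $C(F)$.
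By separability, $O$ is countable.
By Baire's theorem, it contains an isolated point $x$.

The corner cut down by $1_{\{x\}}$ contains all compact operators on $1_{\{x\}}\cH$ and has a faithful tracial state.
Hence this space is finite-dimensional, and the corner is a full matrix algebra.
By~\ref{f:corner}, the stabilizer of $x$ is trivial and $1_{\{x\}}$ has rank one.
Thus $x$ is transient.
The vector state of $1_{\{x\}}$ is $\ev_x\circ\E$, so $\pi\cong\pi_x$.
The orbit of $x$ is the set of all joint eigenvalues.
\end{proof}

\begin{lemma}\label{l:path}
Let $(\pi_t)_{t\in[0,1]}$ be a point-norm continuous path of GCR representations of $A$.
If one of the kernels is induced, then all of them are.
\end{lemma}
\begin{proof}
The set of $t$ for which $\ker\pi_t$ is induced is closed by Lemma~\ref{l:limit}.
We show that it is open.
Let $t_0$ belong to it.
By Lemma~\ref{l:recognition}, there is a real $f\in C(X)$ such that $\pi_{t_0}(f)$ is the rank-one projection associated with a transient point.

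By functional calculus, this projection extends to a norm continuous path of rank-one projections $q_t\in\pi_t(C(X))$ on an interval around $t_0$.
Each $q_t$ is the indicator function of an isolated point $x_t$ of $\supp\ker\pi_t$.
For $g\neq e$, the number $\|q_t\pi_t(u_g)q_t\|$ is $1$ if $gx_t=x_t$ and $0$ otherwise.
It is continuous in $t$ and vanishes at $t_0$, so it vanishes on the whole interval.
Therefore, the vector state of $q_t$ is $\ev_{x_t}\circ\E$, and $\ker\pi_t=\ker\pi_{x_t}$.
\end{proof}

We identify ideals of $A$ with ideals of $A\otimes\cK$.

\begin{proposition}\label{p:isotopy}
Let $(\alpha_t)$ be a point-norm continuous path of automorphisms of $A\otimes\cK$ with $\alpha_0=\id$.
Then each $\alpha_t$ permutes the induced ideals, and $\alpha_t(I^\natural)=\alpha_t(I)^\natural$ for every ideal $I$.
\end{proposition}
\begin{proof}
The representation $a\mapsto(\pi_x\otimes\id)(\alpha_t(a\otimes e_{11}))$ has kernel $\alpha_t^{-1}(\ker\pi_x)$.
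If $x$ is transient, this kernel is induced by Lemma~\ref{l:path}.
By Lemmas~\ref{l:connect} and~\ref{l:limit}, it is induced for every $x$.
Taking intersections, we see that $\alpha_t^{-1}$ preserves induced ideals.
The path $(\alpha_t^{-1})$ gives the same conclusion for $\alpha_t$.
The last statement follows from Lemma~\ref{l:support}.
\end{proof}

\section{Isomorphisms preserve induced ideals}\label{s:iso}

Let $(W,H)$ be a second base system, with Bernoulli extension $Y$ and algebra $B=\cB_{d'}(W,H)$.
Fix a $*$-isomorphism $\theta\colon A\otimes\cK\to B\otimes\cK$, and use it to identify the ideals of $A$ and $B$.
An ideal $I$ now has two supports, $\supp_XI$ and $\supp_YI$, and it may be $X$-induced or $Y$-induced.
We write $I^{\natural_Y}$ for the ideal induced from $\supp_YI$.

\subsection{Marker flows}

A \emph{displacement} over $z$ is a family $v=(v_h)_{h\in D}$, where $D\subset G^z\setminus\{e\}$ is finite and each $v_h\in(-\frac12,\frac12)^d$ has finitely many non-zero coordinates.
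Such vectors have dense image in $K$, and the segments $[0,1]v_h\subset K$ avoid $m$.
Choose Lipschitz functions $\psi,\chi\colon K\to[0,1]$ with disjoint supports, such that $\psi(m)=1$ and $\chi=1$ near $0$ and near all these segments.

A \emph{speed} is a continuous function $\kappa\colon X\to[0,\infty)$ that is $\rho$-Lipschitz, uniformly over the fibers, and vanishes at $y$ unless $D\subset G^{p(y)}$.
Consider the following differential equation on the fibers of $X$:
\begin{equation}\label{e:flow}
\dot y_k=\chi(y_k)\sum_{\substack{g\in G^{p(y)},\ h\in D\\ gh=k}}\psi(y_g)\,\kappa(g^{-1}y)\,v_h.
\end{equation}
In words, a letter close to $m$ at the site $g$ pushes the letters on $gD$.

The sum has at most $|D|$ terms, so the vector field is bounded and Lipschitz in the supremum norm.
The Picard iterates are continuous in the topology of $X$ and converge uniformly on bounded time intervals.
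Thus~\eqref{e:flow} defines a continuous flow $(\alpha_t)$ on $X$, which is equivariant by uniqueness of solutions.
We call it a \emph{marker flow}.
Letters in $\supp\psi$ do not move, and other letters never enter $\supp\psi$, because $\chi$ vanishes near this set.

A marker flow acts on $A$ by automorphisms that fix each $u_g$ and send $\ker\pi_x$ to $\ker\pi_{\alpha_t(x)}$.
It has two properties.
\begin{enumerate}[label=(M\arabic*)]
\item\label{m:commute}
We have $\alpha_t(I^{\natural_Y})=\alpha_t(I)^{\natural_Y}$ for all $I$.
This is Proposition~\ref{p:isotopy} for $B$, applied to $\theta(\alpha_t\otimes\id)\theta^{-1}$.
\item\label{m:fix}
If $\kappa$ vanishes on $\supp_XI$, then $\alpha_t(I)=I$.
Indeed, the flow fixes $\supp_XI$ pointwise, so $\alpha_t(a)-a\in I$ for all $a$ and $t$.
\end{enumerate}

\subsection{Configurations with one non-zero letter}

\begin{lemma}\label{l:particle}
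For every $z\in Z$, the ideal $\ker\pi_{\xi(z)}$ is $Y$-induced.
\end{lemma}
\begin{proof}
For $x\in X$, put
\[
R(x)=(\ker\pi_x)^{\natural_Y},\qquad F(x)=\supp_XR(x).
\]
By~\ref{m:commute}, every marker flow satisfies
\begin{equation}\label{e:equivariance}
R(\alpha_t(x))=\alpha_t(R(x)),\qquad F(\alpha_t(x))=\alpha_t(F(x)).
\end{equation}
From now on, let $x=\xi(z)$ and $L=\supp_Y\ker\pi_x$.
The orbit of $x$ is not dense, so $\ker\pi_x\neq0$.
Applying~\ref{f:intersection} on both sides, we get $L\neq Y$, $R(x)\neq0$ and $F(x)\neq X$.

\medskip\noindent
\emph{Step 1: $x$ is not an accumulation point of $F(x)$.}
Choose a cylinder $U$ disjoint from $F(x)$, and two disjoint places $D_1,D_2$ for $U$ over $z$ that avoid $e$.
Choose displacements $v^i$ on $D_i$ such that $x+v^i$ has an occurrence of $U$ in the place $D_i$.
Let $V$ be a clopen neighborhood of $z$ over which these remain places for $U$.
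Fix $\psi$ and $\chi$ that suit both displacements.

Every $y\in X$ close enough to $x$ satisfies the following conditions for $i=1,2$:
\begin{itemize}
\item $p(y)\in V$, $\psi(y_e)>0$, and $\psi(y_g)=0$ for $g\in D_iD_i^{-1}\setminus\{e\}$;
\item $\chi=1$ on $y_h+[0,1]v^i_h$ for $h\in D_i$;
\item $y+v^i$ has an occurrence of $U$ in the place $D_i$.
\end{itemize}
Let $y\neq x$ be such a point.
We choose $k\in G$ and $i\in\{1,2\}$ as follows.
If $p(y)\neq z$, take $k=e$ and $i=1$.
If $p(y)=z$ and $\psi(y_k)>0$ for some $k\neq e$, take this $k$ and $i=1$.
Otherwise, take any $k$ with $y_k\neq x_k$, and $i$ with $k\notin D_i$.

Consider the marker flow with displacement $v^i$ and speed
\[
\kappa(w)=1_V(p(w))\bigl(\dist_Z(p(w),z)+|w_k-x_k|\bigr),
\]
where $\dist_Z$ is a metric on $Z$.
It fixes $x$, so it preserves $F(x)$ by~\eqref{e:equivariance}.
In each of the three cases the letter $y_k$ does not move, so $\kappa$ is a positive constant along the trajectory of $y$.
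The letters on $D_i$ are pushed only by the site $e$.
They therefore move with a constant positive multiple of the velocity $v^i$, until $U$ occurs.
The trajectory of $y$ is thus not contained in $F(x)$, and so $y\notin F(x)$.

\medskip\noindent
\emph{Step 2: $x\in F(x)$.}
Suppose not, and let $v$ be any displacement over $z$.
The segment $x+tv$, $t\in[0,1]$, is a trajectory of the marker flow with speed $1_V\circ p$, for a small clopen $V\ni z$.
By~\eqref{e:equivariance}, we have $x+tv\notin F(x+tv)$ for all $t$.

Fix $t_0$, and choose a speed that vanishes on $F(x+t_0v)$ and is positive at $x+t_0v$.
The resulting flow moves $x+t_0v$ along the segment in both time directions, and it fixes $R(x+t_0v)$ by~\ref{m:fix}.
Hence $R(x+tv)$ is locally constant in $t$, and $R(x+v)=R(x)$.

Consequently, all the ideals $\ker\pi_{x+v}$ have $Y$-support $L$.
Their intersection then contains $C_0(Y\setminus L)\neq0$.
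But the orbits of the points $x+v$ have dense union by Lemma~\ref{l:places}, so this intersection is zero.
This is a contradiction.

\medskip\noindent
\emph{Step 3: conclusion.}
We now know that $x$ is isolated in $F(x)$.
Its stabilizer is trivial, so the corner of $A/R(x)$ cut down by $1_{\{x\}}\in C(F(x))$ is one-dimensional.
This projection generates an ideal $J/R(x)$ isomorphic to the compact operators.
The only irreducible representation of $A/R(x)$ that does not vanish on it is $\pi_x$.

We have $x\notin\supp_XJ$.
Choose a non-zero displacement, and a speed that vanishes on $\supp_XJ$ and is positive at $x$.
By~\ref{m:fix} and~\ref{m:commute}, the flow fixes $J^{\natural_Y}$.
It moves the isolated point $x$ out of $F(x)$, so it does not fix $R(x)$.
Hence $J^{\natural_Y}\neq R(x)$, that is, $\supp_YJ\subsetneq L$.

Now view $J/R(x)$ as an ideal of $B/R(x)=C(L)\rtimes_rH$.
It is again isomorphic to the compact operators on some Hilbert space, and it meets $C(L)$ non-trivially.
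It therefore contains $1_{\{y\}}$ for an isolated point $y\in L$.
The corresponding corner is a full matrix algebra, so $y$ has trivial stabilizer by~\ref{f:corner}.
Thus $\pi_y$ is an irreducible representation of $B/R(x)$ that does not vanish on $J$.
We conclude that $\ker\pi_y=\ker\pi_x$.
\end{proof}

\begin{theorem}\label{t:ideals}
An ideal is $X$-induced if and only if it is $Y$-induced, and the operation $\natural$ is the same for $X$ and $Y$.
The relation $\ker\pi_x=\ker\pi_y$ defines a bijection between the orbits of transient points in $X$ and in $Y$.
For such $x$ and $y$, we have $\pi_x\otimes\id\cong(\pi_y\otimes\id)\circ\theta$.
\end{theorem}
\begin{proof}
For $x\in X$, consider the representation $b\mapsto(\pi_x\otimes\id)(\theta^{-1}(b\otimes e_{11}))$ of $B$.
Its kernel is $\ker\pi_x$, it depends $\rho$-continuously on $x$, and it is GCR when $x$ is transient.
By Lemma~\ref{l:connect}, every $x$ is a $\rho$-limit of points joined to $\xi(p(x))$ by $\rho$-continuous transient paths.
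Lemmas~\ref{l:particle}, \ref{l:path} and~\ref{l:limit} show that $\ker\pi_x$ is $Y$-induced.
Taking intersections and exchanging the two sides, we get the first statement.
The statement about $\natural$ follows from Lemma~\ref{l:support}, and the rest from Lemma~\ref{l:recognition}.
\end{proof}

\section{Homotopy of transient loops}\label{s:homotopy}

This section involves only the space $X$.
Changing finitely many letters of a transient point may create a finite stabilizer.
We begin by removing such stabilizers by general position.

\begin{lemma}\label{l:perturb}
Let $C$ be compact and metrizable, and let $x\colon C\to X$ be almost transient.
\begin{enumerate}
\item\label{i:open}
There is $\varepsilon>0$ such that all $\varepsilon$-perturbations of $x$, and the linear homotopies between them, are almost transient.
If $x$ is transient, we can arrange that they are transient.
\item\label{i:dense}
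If $\dim C\leq2$, then $x$ has arbitrarily small transient perturbations.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{i:open}
Choose finitely many compact sets $N_j$ whose interiors cover $C$, open sets $U_j\supset x(N_j)$, and one finite set $S$ as in Definition~\ref{d:transient}.
Let $3\varepsilon<\dist(x(N_j),X\setminus U_j)$ for all $j$.
An $\varepsilon$-perturbation moves each translate of $x(s)$ by at most $\varepsilon$.
So Definition~\ref{d:transient} still holds with the same $S$, if we replace $U_j$ by the $2\varepsilon$-neighborhood of $x(N_j)$.

\ref{i:dense}
The stabilizers of all values of small perturbations lie in $S$.
Fix $g\in S\setminus\{e\}$.
After passing to a clopen partition of $C$, we can find $k_1,k_2,k_3$ that are sites over every $p(x(s))$, such that the six elements $k_i,gk_i$ are distinct.
Consider the map
\[
C\to\T^3,\qquad s\mapsto\bigl(x^{(1)}_{k_i}(s)-x^{(1)}_{gk_i}(s)\bigr)_{i=1}^3.
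\]
Since $\dim C\leq2$, an arbitrarily small change makes it omit the value $0$~\cite[Chapter~VI]{HW41}.
We realize this change by perturbing the letters at $k_1,k_2,k_3$.
Afterwards, no $x(s)$ is fixed by $g$, and this persists under small perturbations.
Repeating the procedure for each $g\in S\setminus\{e\}$ makes all stabilizers trivial.
\end{proof}

We write $\gamma*\gamma'$ for the concatenation of two loops with the same base point.

\begin{definition}
A \emph{loop invariant} is an integer-valued function $\nu$ on the transient loops in $X$ with the following properties.
\begin{enumerate}[label=(L\arabic*)]
\item\label{l:family}
For every transient map $\Gamma\colon C\times S^1\to X$, where $C$ is $[0,1]$ or $\N^*$, the function $s\mapsto\nu(\Gamma(s,\cdot))$ is locally constant.
\item\label{l:product}
It vanishes on constant loops, and $|\nu(\gamma*\gamma')|\leq|\nu(\gamma)|+|\nu(\gamma')|$.
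\end{enumerate}
\end{definition}

\begin{lemma}\label{l:extend}
A loop invariant takes the same value on all sufficiently small transient perturbations of an almost transient loop.
This extends it to almost transient loops, and~\ref{l:family} and~\ref{l:product} then hold for almost transient maps.
\end{lemma}
\begin{proof}
Take $\varepsilon$ from Lemma~\ref{l:perturb}.
Two transient $\varepsilon$-perturbations $\gamma_0,\gamma_1$ of the loop are joined by an almost transient homotopy.
Perturb this homotopy to a transient one, so slightly that its ends are joined to $\gamma_0$ and $\gamma_1$ by transient linear homotopies.
Then $\nu(\gamma_0)=\nu(\gamma_1)$.
To get~\ref{l:family} and~\ref{l:product}, apply Lemma~\ref{l:perturb} to $C\times S^1$, to a point, and to a wedge of two circles.
\end{proof}

A loop is \emph{finitely supported} if its letters vanish outside a fixed finite set.
By Lemma~\ref{l:places}, such a loop is almost transient exactly when each of its points has a non-zero letter.
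The same holds for homotopies with a fixed finite support.

\begin{proposition}\label{p:reduction}
A loop invariant that vanishes on all finitely supported almost transient loops is zero.
\end{proposition}
\begin{proof}
Let $\gamma$ be a transient loop over $z$.
There are a finite open cover $\{N_j\}$ of $S^1$ and cylinders $U_j$ such that, for $s\in N_j$, the cylinder $U_j$ occurs in $\gamma(s)$ at $e$ and nowhere else.
Let $E_0$ be the union of their windows.

By Lemma~\ref{l:places}, there is a point in which every $U_j$ occurs twice.
A small cylinder $U$ around it occurs in no $\gamma(s)$.
Shrinking $U$, we may assume that it allows only non-zero letters on its window.
Choose places $D_1,D_2$ for $U$ over $z$, disjoint from each other and from $E_0$.
Choose $c_i\in K^{D_i}$ that makes $U$ occur in the place $D_i$.

Overwriting the letters of $\gamma(s)$ on $D_1$ and $D_2$ defines a map
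\[
\Xi\colon S^1\times K^{D_1}\times K^{D_2}\to X.
\]
It is almost transient: the occurrences of the $U_j$ at $e$ survive, and any new occurrence meets $D_1\cup D_2$.
The loop $\gamma$ is the image of a loop in this product.
As $K$ is path connected, the latter is freely homotopic to a concatenation of two loops, the first with $K^{D_1}$-component constantly $c_1$ and the second with $K^{D_2}$-component constantly $c_2$.
It suffices to show that $\nu(\gamma')=0$, where $\gamma'$ is the image of either of them under $\Xi$.

Exhaust $G$ by finite sets $E_n\supset D_1\cup D_2$.
Let $\gamma'_n$ be obtained from $\gamma'$ by replacing the letters outside $E_n$ by zeros, and put $\gamma'_\infty=\gamma'$.
This is a continuous map on $\N^*\times S^1$, and $U$ occurs at one fixed site in all its values.
Any occurrence of $U$ avoids the new zeros.
It must then meet $D_1\cup D_2$, since $U$ does not occur in $\gamma$.
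So the family is almost transient, and $\nu(\gamma')=\nu(\gamma'_n)=0$ for large $n$.
\end{proof}

\begin{proposition}\label{p:vanishing}
If a loop invariant satisfies $\nu(g\gamma)=\nu(\gamma)$ whenever $g\gamma$ is defined, then it is zero.
\end{proposition}
\begin{proof}
The assumption passes to almost transient loops.
By Proposition~\ref{p:reduction}, we only need to consider such a loop $\gamma$ over $z$ supported in a finite set $E$.
Choose distinct $g_n\in G^z$ such that $g_n^{-1}z$ converges to some $z'$, and a finite $M\subset G^{z'}$ with $|M|>|E|$.
Discarding finitely many $n$, we may assume that $g_nM\subset G^z\setminus E$.

Let $\mu$ have the letter $m$ on $M$ and zeros elsewhere.
Gradually adding $g_n\mu$ to $\gamma$ is an almost transient homotopy.
Translating by $g_n^{-1}$, we obtain
\[
\nu(\gamma)=\nu(\gamma_n),\qquad\text{where }\gamma_n=g_n^{-1}\gamma+\mu.
\]
The loops $\gamma_n$ converge to the constant loop at $(z',\mu)$.

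The resulting family on $\N^*\times S^1$ is almost transient.
Indeed, it lies in the open set $O$ of points whose letters on $M$ are all non-zero.
If $k^{-1}\gamma_n(s)\in O$, then $kM\subset M\cup g_n^{-1}E$.
Since $|M|>|E|$, this forces $k\in MM^{-1}$.
Hence $\nu(\gamma_n)=0$ for large $n$.
\end{proof}

\section{Reconstruction of the base system}\label{s:reconstruct}

We return to the isomorphism $\theta$.
For transient points $x\in X$ and $y\in Y$, write $x\sim y$ if $\ker\pi_x=\ker\pi_y$.
A \emph{lift} of a transient map $x\colon C\to X$ is a continuous map $y\colon C\to Y$ with $x(s)\sim y(s)$ for all $s$.
Parameter spaces are compact and metrizable.

\begin{lemma}\label{l:lift}
Let $x\colon C\to X$ be transient.
\begin{enumerate}
\item\label{i:local}
If $x(s_0)\sim y_0$, then $x$ has a transient lift near $s_0$ with value $y_0$ at $s_0$.
\item\label{i:unique}
Every lift is transient.
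Two lifts satisfy $y'(s)=h(s)y(s)$ for a unique function $h\colon C\to H$, and this function is locally constant.
\item\label{i:homotopy}
If $C=C'\times[0,1]$, then every lift on $C'\times\{0\}$ extends uniquely to $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{i:local}
Take $N$ and $U$ as in Definition~\ref{d:transient}, with $N$ compact, $U$ open and $x(N)\subset U$.
Let $F$ be the subshift generated by $x(N)$.
Then $x(N)=F\cap U$ is clopen in $F$ and disjoint from its non-trivial translates.
Its indicator function $q$ therefore satisfies $q(A/I(F))q=C(x(N))$.
Let $J/I(F)$ be the ideal generated by $q$, and write $\Pi_s=\pi_{x(s)}\otimes\id$.
This ideal has Hausdorff spectrum $x(N)$, so $s\mapsto\|\Pi_s(a)\|$ is continuous on $N$ for every $a\in J\otimes\cK$.

Since $x(s_0)\notin\supp_XJ$, we have $J^\natural\not\subset\ker\pi_{x(s_0)}$.
By Theorem~\ref{t:ideals}, this gives $y_0\notin\supp_YJ$.
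Choose a continuous $f\colon Y\to[0,1]$ with $f(y_0)=1$ that vanishes on $\supp_YJ$ and on the rest of the orbit of $y_0$.
Then $a=\theta^{-1}(f\otimes e_{11})$ lies in $J\otimes\cK$.
The non-zero eigenvalues of $\Pi_s(a)$, with multiplicity, are the non-zero values of $f$ on the orbit corresponding to $x(s)$.
In particular, $\Pi_{s_0}(a)$ is a rank-one projection.

Choose $b\in((A/I(F))\otimes\cK)(q\otimes e_{11})$ with $\Pi_{s_0}(bb^*)=\Pi_{s_0}(a)$.
Each $\Pi_s(bb^*)$ has rank at most one.
For $s$ near $s_0$, we have
\[
\|\Pi_s(a)-\Pi_s(bb^*)\|<\tfrac12<\|\Pi_s(a)\|.
\]
So $\Pi_s(a)$ has exactly one eigenvalue above $\frac12$, counted with multiplicity.
In other words, there is exactly one point $y(s)$ in $O=\{f>\frac12\}$ with $x(s)\sim y(s)$.

For $f'\in C_0(O)$, the function $|f'(y(s))|=\|\Pi_s(\theta^{-1}(f'\otimes e_{11}))\|$ is continuous.
Hence $y$ is continuous, and the set $O$ shows that it is transient.

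\ref{i:unique}
Any lift with value $y_0$ at $s_0$ stays in $O$ near $s_0$, so it agrees there with the lift just constructed.
This proves transience.
Applying the same observation to $y'$ and $h(s_0)y$ shows that $h$ is locally constant.

\ref{i:homotopy}
Paths stay in fibers, so an element of $H$ that is defined at one point of a path is defined along all of it.
By~\ref{i:local} and~\ref{i:unique}, the germs of lifts over an interval thus form a covering space.
Hence paths lift uniquely.
For continuity at $s_0\in C'$, cover $\{s_0\}\times[0,1]$ by finitely many boxes carrying lifts that agree with the lifted path.
By~\ref{i:unique}, these agree with the initial lift, and with each other at the junction times, on a neighborhood of $s_0$.
\end{proof}

\begin{proposition}\label{p:global}
There is a map $\Phi$ from the transient points of $X$ to those of $Y$ such that $\Phi\circ x$ is a lift of $x$ for every transient map $x$.
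\end{proposition}
\begin{proof}
For a transient loop $\gamma$, put $\nu(\gamma)=0$ if its lifts as a path are closed, and $\nu(\gamma)=1$ otherwise.
By Lemma~\ref{l:lift}, this is a loop invariant.
The loops $\gamma$ and $g\gamma$ have the same lifts, so $\nu=0$ by Proposition~\ref{p:vanishing}.

Since $Z$ is zero-dimensional, local lifts of $\xi$ can be assembled to a lift $\tilde\xi\colon Z\to Y$.
By Lemmas~\ref{l:connect} and~\ref{l:perturb}, every transient point $x$ over $z$ is joined to $\xi(z)$ by a transient path.
Lift this path starting at $\tilde\xi(z)$, and let $\Phi(x)$ be its endpoint.
This does not depend on the path because $\nu=0$.

Let $x\colon C\to X$ be transient.
If $C$ is zero-dimensional, the same two lemmas give a transient homotopy from $\xi\circ p\circ x$ to $x$.
Then $\Phi\circ x$ is continuous by Lemma~\ref{l:lift}.
The general case follows, as $C$ is a quotient of the Cantor set.
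\end{proof}

\begin{theorem}\label{t:main}
Let $(Z,G)$ and $(W,H)$ be base systems.
If $\cB_d(Z,G)$ and $\cB_{d'}(W,H)$ are stably isomorphic, then the groupoids $G\ltimes Z$ and $H\ltimes W$ are Kakutani equivalent.
For $d=d'=\infty$, the converse also holds.
\end{theorem}
\begin{proof}
Take $\Phi$ from Proposition~\ref{p:global}.
It sends transient points over $z$ to points over $\varphi(z)$, where $\varphi=p\circ\Phi\circ\xi\colon Z\to W$ is continuous.

Let $x$ be a transient point over $z$, and suppose that $gz$ is defined.
There is a unique element $c(g,z)\in H$ with
\begin{equation}\label{e:cocycle}
\Phi(gx)=c(g,z)\Phi(x).
\end{equation}
By Lemma~\ref{l:lift}, it is locally constant when $x$ varies along a transient map.
Applied to paths, this shows that it depends only on $g$ and $z$.
Applied to $\xi$, it shows that $c(g,z)$ is locally constant in $z$.
By uniqueness, $(g,z)\mapsto(c(g,z),\varphi(z))$ is a continuous functor $G\ltimes Z\to H\ltimes W$.

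Construct $\Phi'$, $\varphi'$ and $c'$ from $\theta^{-1}$.
The same reasoning gives a locally constant $\eta\colon Z\to G$ with $\Phi'\Phi(x)=\eta(p(x))x$.
Therefore,
\begin{equation}\label{e:natural}
\varphi'\varphi(z)=\eta(z)z,\qquad c'\bigl(c(g,z),\varphi(z)\bigr)=\eta(gz)\,g\,\eta(z)^{-1}.
\end{equation}
Symmetric identities hold in the other order.
So the two functors form an equivalence of categories, and both $\varphi$ and $\varphi'$ are locally injective.

Choose a non-empty clopen $V\subset Z$ on which $\eta$ is constant, so small that $\varphi'$ is injective on an open set $O\supset\varphi(V)$.
Then $\varphi|_V$ is injective, and $\varphi(V)=O\cap(\varphi')^{-1}(\varphi'\varphi(V))$ is open as well as compact.
Our functor is fully faithful, so it restricts to a continuous bijection
\[
(G\ltimes Z)|_V\to(H\ltimes W)|_{\varphi(V)}.
\]
This bijection is open because $c$ is locally constant.
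Hence the groupoids are Kakutani equivalent.

For the converse, let $d=\infty$ and let $V\subset Z$ be non-empty and clopen.
By minimality, $1_VA1_V$ is a full corner, so it is stably isomorphic to $A$ by Brown's theorem~\cite{Bro77}.
It suffices to show that it depends only on the groupoid $(G\ltimes Z)|_V$.

Choose a locally constant $t\colon Z\to G$ such that $t(z)z\in V$ for all $z$, with $t=e$ on $V$.
For $w\in V$, the set $T(w)=\{t(z)\colon t(z)z=w\}$ is finite, non-empty, and locally constant in $w$.
For $z\in V$, we have
\[
G^z=\bigsqcup_{g\colon g^{-1}z\in V}g\,T(g^{-1}z).
\]
Fix a homeomorphism $K^T\cong K$ for each finite non-empty $T\subset G$, and use it to merge the letters in each block.
This identifies $p^{-1}(V)$ equivariantly with the space of pairs consisting of a point $z\in V$ and a $K$-labeling of the arrows of $(G\ltimes Z)|_V$ with range $z$.
The topology of this space is generated by the projection to $V$ and the labels along compact open bisections.
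Both the space and the action on it depend only on $(G\ltimes Z)|_V$.
The same is then true of the reduced $C^*$-algebra of this action, which is $1_VA1_V$.
\end{proof}

\section{Wreath products and multivariable dynamical systems}\label{s:applications}

\subsection{Wreath products}

If $Z$ is a point with the trivial action of an infinite group $G$, then $X=K^G$ and $\cB_d(Z,G)=C^*_r(\Z^d\wr G)$.

\begin{theorem}\label{t:wreath}
Let $G$ and $H$ be countably infinite groups and let $1\leq d,d'\leq\infty$.
Then $C^*_r(\Z^d\wr G)$ and $C^*_r(\Z^{d'}\wr H)$ are stably isomorphic if and only if $d=d'$ and $G\cong H$.
\end{theorem}
\begin{proof}
Only one direction needs a proof.
By~\eqref{e:natural} and its symmetric version, $c\colon G\to H$ is an isomorphism.
Moreover, $\Phi$ is a bijection between the sets of transient points.
It is equivariant by~\eqref{e:cocycle} and preserves transient maps in both directions.
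It remains to recover $d$.

Consider the $\T$-valued functions $f$ on the transient points of $X$ whose compositions with all transient maps are continuous.
The winding number $\nu_f(\gamma)$ of $f\circ\gamma$ is a loop invariant, additive under concatenation.
These invariants form a $G$-module $M(X)$, and $\Phi$ identifies $M(X)$ with $M(Y)$ compatibly with $c$.
We claim that the characters of the compact group $X$ give an isomorphism $\bigoplus_G\Z^d\cong M(X)$.
The coinvariants of $M(X)$ are then $\Z^d$, so $d=d'$.

Let $\ell_{g,i}$ be the loop that runs once around the $i$th circle at the site $g$.
Put $n_{g,i}=\nu_f(\mu+\ell_{g,i})$, where $\mu\neq0$ is finitely supported and $\mu_g=0$.
Any two choices of $\mu$ are joined by a finitely supported path of such choices, so $n_{g,i}$ does not depend on $\mu$.
For a character, these numbers are its coefficients.
This proves injectivity.

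Now let $f$ be arbitrary, and let $\mu$ have exactly two non-zero letters.
As $(g,i)\to\infty$ with $\mu_g=0$, the loops $\mu+\ell_{g,i}$ converge to a constant loop.
They form an almost transient family, by the counting argument in Proposition~\ref{p:vanishing}.
Using two such $\mu$ with disjoint supports, we see that only finitely many $n_{g,i}$ are non-zero.
After subtracting a character, we may assume that they all vanish.

Let $\gamma$ be an almost transient loop supported in a finite set $E$.
Then $\nu_f(\gamma)=\nu_f(\mu+\gamma)$ for a finitely supported $\mu\neq0$ that vanishes on $E$.
All homotopies and families of loops in $\mu+K^E$ are almost transient.
If $d<\infty$, the loop $\mu+\gamma$ is homotopic there to a product of the loops $\mu+\ell_{g,i}$ and their inverses.
If $d=\infty$, it is a limit of loops homotopic to such products, obtained by projecting to finitely many circles.
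In both cases $\nu_f(\gamma)=0$.
Proposition~\ref{p:reduction} gives $\nu_f=0$, which proves surjectivity.
\end{proof}

\subsection{Multivariable dynamical systems}

Let $(\Omega,\sigma)$ be an $n$-variable dynamical system, that is, a non-empty compact metrizable space with continuous self-maps $\sigma_1,\ldots,\sigma_n$.
It is \emph{surjective} if $\Omega=\bigcup_i\sigma_i(\Omega)$.
It is \emph{minimal} if no proper non-empty closed subset is invariant under all $\sigma_i$.
Minimal systems are surjective.

The \emph{path space} of a surjective system is
\[
Z_\sigma=\{(\omega_0,i_1,\omega_1,i_2,\omega_2,\ldots)\colon\sigma_{i_k}(\omega_k)=\omega_{k-1}\text{ for all }k\geq1\}.
\]
The free group $\F_n=\langle s_1,\ldots,s_n\rangle$ acts partially on it, with clopen domains, by
\[
s_i(\omega_0,i_1,\omega_1,\ldots)=(\sigma_i(\omega_0),i,\omega_0,i_1,\omega_1,\ldots),
\]
where reduced words act by composition.
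The \emph{path groupoid} $\F_n\ltimes Z_\sigma$ is the Deaconu--Renault groupoid of the shift on $Z_\sigma$, and it is amenable.
Davidson and Roydor~\cite{DR10} proved that, for a surjective system, the $C^*$-envelope of the tensor algebra $\mathcal A(\Omega,\sigma)$ is the $C^*$-algebra of this groupoid.

Let $\F_n^+$ be the free monoid and $K=\T^\infty$.
The one-sided Bernoulli extension of $(\Omega,\sigma)$ is the system
\[
\hat\Omega=\Omega\times K^{\F_n^+},\qquad\hat\sigma_i\bigl(\omega,(a_w)_w\bigr)=\bigl(\sigma_i(\omega),(a_{ws_i})_w\bigr).
\]

\begin{theorem}\label{t:mds}
Let $(\Omega,\sigma)$ and $(\Lambda,\tau)$ be minimal multivariable dynamical systems on zero-dimensional spaces, possibly with different numbers of maps.
The $C^*$-envelopes of $\mathcal A(\hat\Omega,\hat\sigma)$ and $\mathcal A(\hat\Lambda,\hat\tau)$ are stably isomorphic if and only if the path groupoids of $(\Omega,\sigma)$ and $(\Lambda,\tau)$ are Kakutani equivalent.
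\end{theorem}
\begin{proof}
A basic open subset of $Z_\sigma$ prescribes $i_1,\ldots,i_k$ and an open set containing $\omega_k$.
Every forward orbit in $\Omega$ is dense, so every orbit in $Z_\sigma$ meets this subset.
Positive words act everywhere, so the sets of sites are infinite.
Thus $(Z_\sigma,\F_n)$ is a base system.

The system $(\hat\Omega,\hat\sigma)$ is surjective.
A path in it consists of a path $z\in Z_\sigma$ and configurations $a^k\in K^{\F_n^+}$ with $a^{k-1}_w=a^k_{ws_{i_k}}$.
The sites over $z$ are the elements $s_{i_1}\cdots s_{i_k}w^{-1}$ with $k\geq0$ and $w\in\F_n^+$.
The displayed relation between the $a^k$ says precisely that we can consistently put the letter $a^k_w$ at this site.
This identifies $Z_{\hat\sigma}$ equivariantly with the Bernoulli extension of $(Z_\sigma,\F_n)$.
Hence the $C^*$-envelope of $\mathcal A(\hat\Omega,\hat\sigma)$ is $\cB_\infty(Z_\sigma,\F_n)$, and Theorem~\ref{t:main} applies.
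\end{proof}

\end{document}
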